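# The bilinear Hilbert transform along arbitrary polynomial curves: uniform bounds and the exact range

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the bilinear Hilbert transform along any polynomial curve $(P(t),Q(t))$ is bounded in the open Banach triangle, with a constant depending only on the degree and the exponents. No non-flatness is assumed. For polynomial graphs we also characterize boundedness into $L^r$ for $r\le1$, including the critical exponent, in terms of the classical transform along the tangent line. The same characterization holds for the maximal function.

## 1. Introduction

Throughout, $1<p,q<\infty$ and $1/r=1/p+1/q$, and $\|T\|$ is the norm of $T:L^p(\mathbb R)\times L^q(\mathbb R)\to L^r(\mathbb R)$. For real polynomials $P,Q$ and Schwartz functions $f,g$, put
$$H_{P,Q}(f,g)(x)=\mathrm{p.v.}\int f(x+P(t))\,g(x+Q(t))\,\frac{dt}t,$$
$$M_{P,Q}(f,g)(x)=\sup_{\tau>0}\frac1{2\tau}\int_{-\tau}^{\tau}|f(x+P(t))\,g(x+Q(t))|\,dt.$$
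Constant terms can be removed by translating $f$ and $g$, so we assume $P(0)=Q(0)=0$. For graphs we write $H_\gamma=H_{-t,\gamma}$ and $M_\gamma=M_{-t,\gamma}$. The classical operators are $H_{at}$ and $M_{at}$.

### Previous results

*Lines.* For $a\ne-1$ and $r>2/3$, the operator $H_{at}$ is bounded (Lacey–Thiele [LT]), and so is $M_{at}$ (Lacey [La]). Uraltsev and Warchalski [UW] proved
$$\sup_{0<a\le1}\|H_{at}\|<\infty\qquad(r>2/3).\tag{1}$$
For $2<p,q,r'<\infty$ this is due to Grafakos and Li [GrL].

*Non-flat curves.* After the $L^2\times L^2\to L^1$ bounds of [Li, L1], Lie [L2] obtained the range $r\ge1$ for a class of non-flat curves. Its polynomial members are those without a linear term. For these polynomials, Li and Xiao [LX] found the range of $r$ apart from its endpoint. They also proved bounds uniform in the coefficients for $r>(d-1)/d$, where $d$ is the degree. Dong [D] treated pairs $P,Q$ with different degrees and different orders of vanishing at $0$, and conjectured uniformity in the coefficients.

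*Curves with a linear term.* Gaitan and Lie [GaL] treated $\gamma=at+bt^s$ with $s\ne1,2$. Lie [L3] recently treated $\gamma=at+bt^2$ for $r>2/3$, using quadratic and cubic wave packets. The optimal range for general polynomial curves is recorded as open, even in the bilinear case, in [GLZ, Question 1.4].

### New results

**Theorem A.** Let $r>1$. For all real polynomials $P,Q$ of degree at most $d$,
$$\|H_{P,Q}\|\le C(d,p,q).$$

This range is optimal for uniform bounds. Indeed, $H_{t,0}$, $H_{0,t}$ and $H_{t,t}$ are multiples of $g\,\mathcal Hf$, $f\,\mathcal Hg$ and $\mathcal H(fg)$, where $\mathcal H$ is the Hilbert transform.

**Theorem B.** Let $r\le1$, let $d\ge2$, and let $\gamma$ be a real polynomial of degree at most $d$, with $a=\gamma'(0)$. If $a=-1$, then $H_\gamma$ is unbounded. Otherwise, let $\nu$ be the largest multiplicity of a real zero of $1+\gamma'$, with $\nu=0$ if there is none.

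1. $H_\gamma$ is bounded if and only if $r\ge\nu/(\nu+1)$ and $H_{at}$ is bounded.
2. If $r\ge(d-1)/d$ and $|1+a|\ge\delta>0$, then
$$\|H_{at}\|\le\|H_\gamma\|\le C(d,p,q,\delta)\,(1+\|H_{at}\|).$$

The same statements hold with $M$ in place of $H$.

Thus, for $a\neq-1$, the exact range is $r\ge\nu/(\nu+1)$ whenever $a=0$ or $\nu\ge3$. This includes the endpoint missing from [LX]. In the remaining cases we get all $r>2/3$, and what is left is the classical problem for $r\le2/3$.

**Theorem C.** Let $P,Q$ be nonzero polynomials such that $Q/P$ tends to $1$ neither at $0$ nor at $\infty$. Let $\nu$ be the largest multiplicity of a nonzero real zero of $P'-Q'$. Then $H_{P,Q}$ and $M_{P,Q}$ are bounded whenever $r>2/3$ and $r\ge\nu/(\nu+1)$.

**Infinite exponents.** We exclude these. They are covered for quadratic curves in [L3]. The case $q=\infty$ also appears in the statement of the main theorem of [L2], but it fails for $\gamma=t^3$.

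To see this, take $f,g\in C_c^\infty$ with values in $[0,1]$. Let $f=1$ on $[-2R,2R]$, with support in $[-3R,3R]$. Let $g=1$ on $[3R,2R^3]$, with support in $(2R,\infty)$. For $|x|<R$ the integrand vanishes for $t\le0$, so
$$H_{t^3}(f,g)(x)\ge\int_{(4R)^{1/3}}^R\frac{dt}t.$$
Hence $\|H_{t^3}(f,g)\|_p\gtrsim(\log R)\|f\|_p\|g\|_\infty$ for large $R$.

### Method

The governing quantity is the Blaschke curvature of the three-web $x,\ x+P,\ x+Q$:
$$\kappa=\Big(\frac1{P'}\frac d{dt}\Big)^2\log\Big|\frac{Q'}{P'-Q'}\Big|.$$
For polynomials it is a rational function. Curves with $\kappa=0$ become lines after an exponential change of variables. On each of boundedly many ranges of scales, we approximate our curve by one with $\kappa=0$. We then prove a smoothing inequality that begins exactly at the frequency where the approximation stops working. Time-frequency analysis enters only through the quoted results for lines.

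The exponential coordinate appears in [L3], where it is used to reduce the maximal function along $at+bt^2$ to Lacey's theorem. Here we make such a reduction for the singular integral as well. For the connection between web curvature and smoothing, see [Ch]. The last step of Lemma 4 uses the differencing argument of [CLTT]. The decomposition into ranges of monomial behaviour follows [CRW, LX].

## 2. Preliminaries

Let $\mathcal M$ be the Hardy–Littlewood maximal operator. Fix a smooth even $\varphi$, nonincreasing on $[0,\infty)$, equal to $1$ near $[-1,1]$ and supported in $(-2,2)$. Let $S_\lambda$ have multiplier $\varphi(\xi/\lambda)$, and put $\Delta_\lambda=S_\lambda-S_{\lambda/2}$.

With $\rho(t)=\varphi(t)-\varphi(2t)$, define
$$T_j(f,g)(x)=\int f(x+P(t))\,g(x+Q(t))\,\rho(2^{-j}t)\,\frac{dt}t.$$
Define $T_j^+$ in the same way with $dt/|t|$. For a finite interval $J\subset\mathbb Z$, put
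$$T_J=\sum_{j\in J}T_j,\qquad M_J(f,g)=\sup_{j\in J}T_j^+(|f|,|g|).$$

We use the Littlewood–Paley and Fefferman–Stein inequalities. We also use bilinear Riesz–Thorin interpolation, which allows target exponents below $1$, and the inequality
$$\Big\|\sum_{\lambda\in2^{\mathbb Z}}F_\lambda\Big\|_r\lesssim\Big\|\Big(\sum_\lambda|F_\lambda|^2\Big)^{1/2}\Big\|_r\qquad(0<r<\infty),\tag{2}$$
valid when $\widehat F_\lambda$ is supported in $\lambda/4\le|\xi|\le4\lambda$. See [G] for these facts. Geometrically decaying bounds can be summed in $L^r$, since $\|\cdot\|_r^{\min(r,1)}$ is subadditive.

For a family $\mathcal T$ of bilinear operators, let $[\mathcal T]$ be the best constant in
$$\Big\|\sum_kV_k(f_k,g_k)\Big\|_r\le[\mathcal T]\,\|(f_k)\|_{L^p(\ell^2)}\|(g_k)\|_{L^q(\ell^2)}$$
over all finite sequences $V_k\in\mathcal T$. By Fatou's lemma the inequality extends to pointwise convergent series.

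An *admissible average* is an operator
$$A(f,g)(x)=\frac1{|U|}\int_Uf(x+P(t))\,g(x+Q(t))\,dt,$$
where $U$ is an interval, $P,Q\in C^1(U)$, and, for some $\ell>0$ and $0<\beta\lesssim1$,
$$|P|\lesssim\ell,\quad |Q|\lesssim\beta\ell,\quad |P'|,|P'-Q'|\gtrsim\ell/|U|,\quad |Q'|\gtrsim\beta\ell/|U|.$$

**Lemma 1.** The family $\mathcal A$ of admissible averages with given implicit constants satisfies $[\mathcal A]\lesssim1$ for all $1<p,q<\infty$.

*Proof.* Assume $f_k,g_k\ge0$ and put $F_k=A_k(f_k,g_k)$. Let $\mathbb E_k$ be conditional expectation on dyadic intervals of length comparable to $\ell_k$. The change of variables $(x,t)\mapsto(x+P,x+Q)$ gives
$$\mathbb E_kF_k\lesssim\mathcal Mf_k\,\mathcal Mg_k.$$

Suppose $r\le1$. We use a classical martingale concavity argument (cf. [Bu]). Order the indices so that the dyadic lengths are nonincreasing. Put $G_k=\sum_{i\le k}\mathbb E_iF_i$, $G=\max_kG_k$ and $F=\sum_kF_k$. Since $\mathbb E_kG_k=G_k$,
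$$\int FG^{r-1}\le\sum_k\int F_kG_k^{r-1}=\sum_k\int(G_k-G_{k-1})G_k^{r-1}\le\frac1r\int G^r.$$
Hölder's inequality gives $\int F^r\le(\int FG^{r-1})^r(\int G^r)^{1-r}\lesssim\int G^r$. Cauchy–Schwarz and Fefferman–Stein finish this case.

Suppose $p,q>2$. Then
$$F\le\Big(\sum_kA_k(f_k^2,1)\Big)^{1/2}\Big(\sum_kA_k(1,g_k^2)\Big)^{1/2}.$$
The adjoints of $A_k(\cdot,1)$ and $A_k(1,\cdot)$ are dominated by $\mathcal M$, so duality in $L^{p/2}$ and $L^{q/2}$ gives the bound. Interpolation with the case $r=1$ covers the remaining exponents. ∎

An *error term* is an operator dominated pointwise by a bounded number of sums $C\sum_{i\ge0}2^{-i}A_i(|f|,|g|)$, with each $A_i$ admissible. By Lemma 1, a family of error terms with uniform constants has $[\,\cdot\,]\lesssim1$.

**Lemma 2.** Let $X,Y,R>0$, and let $U$ be an interval of length $O(1)$. Let
$$\Phi=\xi\Phi_1(u)+\eta\Phi_2(u)+\Phi_0(u)$$
be real, with $X\Phi_1$, $Y\Phi_2$ and $\Phi_0$ of size $O(R)$ in $C^4(U)$. Let $w$ be compactly supported in $U\times\{|\xi|\lesssim X\}\times\{|\eta|\lesssim Y\}$, with
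$$|\partial_u^i(X\partial_\xi)^k(Y\partial_\eta)^lw|\le w_0\qquad(i\le3,\ \ k,l\le2).$$
Suppose $|\partial_u\Phi|\gtrsim R$ on the support of $w$. Then the bilinear operator with multiplier $\mathfrak m=\int e^{i\Phi}w\,du$ is bounded pointwise by $Cw_0(1+R)^{-1}\mathcal Mf\,\mathcal Mg$.

*Proof.* Put $R_1=1+R$. Integrating by parts three times when $R\ge1$, we get
$$|(X\partial_\xi)^k(Y\partial_\eta)^l\mathfrak m|\lesssim w_0R_1^{k+l-3}.$$
So the kernel is bounded by
$$Cw_0R_1^{-3}XY\,(1+X|y|/R_1)^{-2}(1+Y|z|/R_1)^{-2},$$
which gives the claim. ∎

## 3. The flat models

In this section $0<|\alpha|\lesssim1$ and $|1-\alpha|\gtrsim1$. For $c\in\mathbb R$ put
$$\Gamma_{\alpha,c}(s)=c^{-1}\log(1-\alpha+\alpha e^{cs}),\qquad\Gamma_{\alpha,0}(s)=\alpha s.$$
Then
$$e^{c(x+\Gamma_{\alpha,c}(s))}=(1-\alpha)e^{cx}+\alpha e^{c(x+s)}.\tag{3}$$
Also $\Gamma_{\alpha,c}'(s)=\sigma_\alpha(cs)$, where $\sigma_\alpha(z)=\alpha e^z/(1-\alpha+\alpha e^z)$. For small complex $z$,
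$$\frac{\sigma_\alpha(z)}{1-\sigma_\alpha(z)}=\frac{\alpha e^z}{1-\alpha},\qquad\sigma_\alpha'(z)=\alpha(1-\alpha)(1+O(|z|)).\tag{4}$$

**Lemma 3.** Fix $\alpha$ and $c$, and let $\epsilon_0$ be a sufficiently small constant. The family $\mathcal B$ of operators
$$B^c_{v_0,v_1}(f,g)(x)=\int_{v_0<|s|<v_1}f(x+s)\,g(x+\Gamma_{\alpha,c}(s))\,\frac{ds}s,\qquad 0<v_0<v_1,\ \ |c|v_1\le\epsilon_0,$$
satisfies $[\mathcal B]\lesssim1+\|H_{t,\alpha t}\|$. The corresponding maximal average over $|s|<v$, $|c|v\le\epsilon_0$, has norm $\lesssim\|M_{t,\alpha t}\|$.

*Proof.* Write $B=H_{t,\alpha t}$.

*The untruncated operator.* For independent random signs $\omega_k$, put
$$Z=B\Big(\sum_k\omega_kf_k,\sum_k\omega_kg_k\Big)(x).$$
Then $\mathbb EZ=\sum_kB(f_k,g_k)(x)$. All moments of a polynomial of degree two in random signs are comparable (Bonami's inequality), so $|\mathbb EZ|^r\lesssim\mathbb E|Z|^r$. Integrating in $x$ and using the inequalities of Hölder and Khintchine gives $[\{B\}]\lesssim\|B\|$.

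*Truncations, $c=0$.* Choose smooth $\phi,\tilde\phi$ with values in $[0,1]$, supported in $(-1,1)$ and $(-3,3)$ respectively. Require that $\sum_i\phi(\cdot-i)=1$ and that $\tilde\phi=1$ on $[-2,2]$. Given $v>0$, put $w=|1-\alpha|v$ and
$$f^i=f\,\phi(\cdot/w-i),\qquad g^i=g\,\tilde\phi(\cdot/w-i).$$
The sum $\sum_iB(f^i,g^i)$ is obtained from $B(f,g)$ by inserting a factor in the integrand. This factor lies in $[0,1]$, equals $1$ for $|s|\le v$, and vanishes for $|s|\ge4v$. So the sum differs by an error term from the truncation of $B$ to $|s|<v$.

We have $\sum_i|f^i|^2\lesssim|f|^2$, and likewise for $g$. Apply the bound for $[\{B\}]$ to the doubly indexed family $(f_k^i,g_k^i)$, where $v$ may depend on $k$. Subtracting two truncations proves the case $c=0$.

*The case $c\ne0$.* By dilation and reflection, assume $c=1$. The operators commute with translations and are local at unit scale. It therefore suffices to estimate them on $[0,1]$ for inputs supported in $[-1,2]$; the local estimates add up by Hölder's inequality.

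Put $X=e^x$, $y=X(e^s-1)$, $F=f\circ\log$ and $G=g\circ\log$. By (3), the product of the inputs becomes $F(X+y)G(X+\alpha y)$. Moreover, $ds/s=(1/y+O(1))\,dy$. Hence $B^1_{v_0,v_1}(f,g)(x)-B^0_{v_0,v_1}(F,G)(X)$ is bounded by
$$C\int|F(X+y)G(X+\alpha y)|\,\big(v_0^{-1}1_{|y|\sim v_0}+v_1^{-1}1_{|y|\sim v_1}+1_{|y|\lesssim1}\big)\,dy,$$
which is an error term. The same substitution proves the maximal estimate. ∎

## 4. Smoothing with small curvature

**Lemma 4.** Let $U$ be an interval of length $O(1)$, and let $\psi\in C_c^3(U)$ have norm $O(1)$. Let $0<\beta,\theta\lesssim1$. Suppose that $\Gamma\in C^4(U)$ and $L=\log|\Gamma'/(1-\Gamma')|$ satisfy
$$|\Gamma'|\sim\beta,\quad\|\Gamma'\|_{C^3}\lesssim\beta,\quad|1-\Gamma'|\sim1,\quad|L''|\sim\theta,\quad|L'''|\lesssim\theta.$$
If $\hat g$ is supported in $\lambda/2\le|\eta|\le2\lambda$, then
$$\Big\|\int f(\cdot+s)\,g(\cdot+\Gamma(s))\,\psi(s)\,ds\Big\|_2\lesssim(\lambda\beta\theta)^{-1/28}\|f\|_4\|g\|_4.$$

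*Proof.* Write $\lambda\beta\theta=N^7$. We may assume that $N$ is large. Put $\delta=N^{-2}$, so that
$$\lambda\beta\delta^2\gtrsim N^3,\qquad\lambda\beta\theta\delta^3=N,\qquad\lambda\beta\theta\delta^4=N^{-1}.$$
By a partition of unity and translations, it suffices to prove the bound $N^{-1/4}$ for
$$\mathcal S(f,g)(x)=\int f(x+\delta u)\,g(x+\Gamma(\delta u))\,\chi(u)\,du.$$
Here $0\in U$, $\Gamma(0)=0$, and $\chi$ is bounded in $C^3$ and supported in $(-1,1)\cap\delta^{-1}U$. Put $\alpha=\Gamma'(0)$ and $c=L'(0)=O(1)$.

*Step 1: frequency localization.* Decompose $g=\sum_\omega g_\omega$ smoothly, where $\omega\in\lambda\delta\mathbb Z$, $|\omega|\sim\lambda$, and $\hat g_\omega$ is supported in $|\eta-\omega|\le\lambda\delta$. There are $O(N^2)$ terms. For a large constant $K$, put
$$\hat f_\omega(\xi)=\varphi\Big(\frac{\xi+\alpha\omega}{K\lambda\beta\delta}\Big)\hat f(\xi).$$
Both families of cutoffs have bounded overlap. Interpolation between $L^2$ and $L^\infty$ gives
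$$\sum_\omega\|f_\omega\|_4^4\lesssim\|f\|_4^4,\qquad\sum_\omega\|g_\omega\|_4^4\lesssim\|g\|_4^4.$$

In the variables $\xi'=\xi+\alpha\omega$ and $\eta'=\eta-\omega$, the phase in the multiplier of $\mathcal S$ is
$$\xi'\delta u+\eta'\Gamma(\delta u)+\omega\big(\Gamma(\delta u)-\alpha\delta u\big).$$
The last two terms are $O(\lambda\beta\delta^2)$ in $C^4$. Apply Lemma 2 on each region $|\xi'|\sim X=2^nK\lambda\beta\delta$, $n\ge1$, with $Y=\lambda\delta$ and $R=X\delta$. This gives
$$|\mathcal S(f-f_\omega,g_\omega)|\lesssim N^{-3}\mathcal Mf\,\mathcal Mg.$$
These terms contribute $O(N^{-1})$ in total.

The spectrum of $\mathcal S(f_\omega,g_\omega)$ lies within $O(\lambda\delta)$ of $(1-\alpha)\omega$, so these spectra have bounded overlap. By Plancherel and Cauchy–Schwarz, it remains to prove
$$\|\mathcal S(f_\omega,g_\omega)\|_2\lesssim N^{-1/4}\|f_\omega\|_4\|g_\omega\|_4.$$

*Step 2: reduction to a line with a cubic phase.* By (4), $\Gamma'=\sigma_\alpha(L-L(0))$. For $|s|\le\delta$ we have $L(s)-L(0)=cs+\frac12L''(0)s^2+O(\theta\delta^3)$. Hence
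$$\Gamma(s)-\Gamma_{\alpha,c}(s)=\tfrac16\alpha(1-\alpha)L''(0)s^3+O(\beta\theta\delta^4).$$
Bernstein's inequality gives
$$\|g_\omega(\cdot+y)-e^{i\omega y}g_\omega\|_4\lesssim\lambda\delta|y|\,\|g_\omega\|_4.$$
Thus, up to an $L^2$ error $O(N^{-1})\|f_\omega\|_4\|g_\omega\|_4$, the function $\mathcal S(f_\omega,g_\omega)$ equals
$$\int f_\omega(x+\delta u)\,g_\omega(x+\Gamma_{\alpha,c}(\delta u))\,k(u)\,du,\qquad k(u)=e^{iN'u^3}\chi(u),\quad|N'|\sim N.$$

Rescale $x$ by $\delta$. This replaces $\delta$ by $1$ and $c$ by $c'=c\delta=O(N^{-2})$. As in Lemma 3, localize to $x\in[0,1]$ and to inputs supported in a bounded interval.

Let $\Psi(x)=(e^{c'x}-1)/c'$, or $\Psi(x)=x$ if $c'=0$. Put $X=\Psi(x)$ and $v=\Psi(x+u)-X$. Then $v=u+O(N^{-2})$ and $dv/du=1+O(N^{-2})$. Since $|k'|\lesssim N$,
$$k(u)\,du=\big(k(v)+O(N^{-1})1_{|v|\le2}\big)\,dv.$$
By (3), it now suffices to estimate
$$V(X)=\int F(X+v)\,G(X+\alpha v)\,k(v)\,dv$$
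for arbitrary $F,G\in L^4$.

*Step 3: differencing.* Write $F^{(h)}=F(\cdot+h)\overline F$, and similarly for $G$ and $k$. Then
$$\|V\|_2^2=\int_{|h|\le2}\iint F^{(h)}(y+(1-\alpha)v)\,G^{(\alpha h)}(y)\,k^{(h)}(v)\,dv\,dy\,dh.$$
The phase of $k^{(h)}$ has second derivative $6N'h$. By van der Corput's lemma, its Fourier transform is $O((N|h|)^{-1/2})$. By Plancherel, the inner double integral is $O((N|h|)^{-1/2})\|F\|_4^2\|G\|_4^2$. Integration in $h$ gives $\|V\|_2\lesssim N^{-1/4}\|F\|_4\|G\|_4$. ∎

## 5. Comparison with a model

Let $D=\{1/2\le|u|\le2\}$. For $F=P,Q,Q^0,\kappa$, write $F_j(u)=F(2^ju)$ on $D$. Let $J\subset\mathbb Z$ be a finite interval. Suppose there are powers of two $\ell_j,\beta_j,\theta_j$, with $\beta_j,\theta_j\lesssim1$, such that the following hold for $j\in J$. We put $e_j=\theta_j\beta_j\ell_j$.

- **(H1)** $\|P_j\|_{C^4}\lesssim\ell_j$ and $\|Q_j\|_{C^4}\lesssim\beta_j\ell_j$. Moreover, $|P_j'|,|P_j'-Q_j'|\gtrsim\ell_j$ and $|Q_j'|\gtrsim\beta_j\ell_j$.
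- **(H2)** $|\kappa_j|\sim\theta_j\ell_j^{-2}$ and $|\kappa_j'|\lesssim\theta_j\ell_j^{-2}$.
- **(H3)** The sequences $\ell_j$ and $e_j$ are monotone and take each value $O(1)$ times.

We consider two cases.

- **Curved case.** Here $\theta_j=1$, and we put $Q^0=0$.
- **Flat case.** Here $\beta_j=\beta$ is constant, and there is a function $Q^0$ such that $(P,Q^0)$ satisfies (H1) and $\|Q_j-Q_j^0\|_{C^3}\lesssim e_j$.

The last estimate also holds in the curved case. A superscript $0$ denotes the operators associated with $(P,Q^0)$. Let $\mathcal T^0$ be the family of all $T^0_{J'}$ with $J'$ a subinterval of $J$.

**Proposition 5.** Let $1<p,q<\infty$. In the curved case, $\|T_J\|+\|M_J\|\lesssim1$. In the flat case,
$$\|T_J\|\lesssim1+[\mathcal T^0],\qquad\|M_J\|\lesssim1+\|M_J^0\|.$$

*Proof.* For $j\in J$ and $m\in\mathbb Z$, abbreviate
$$\lambda=2^m/e_j,\qquad\mu=\beta_j\lambda,\qquad g_\lambda=\Delta_\lambda g.$$
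Then $\mu\ell_j\gtrsim2^m$. In both cases, for fixed $m$, the maps $j\mapsto\lambda$ and $j\mapsto\mu$ take each value $O(1)$ times.

Put $V_{j,m}=T_j-T_j^0$ for $m\le0$, and $V_{j,m}=T_j$ for $m>0$. For Schwartz functions we have the uniformly convergent expansion
$$T_J(f,g)=\sum_m\sum_jV_{j,m}(f,g_\lambda)+T_J^0(f,g)-\sum_{m>0}\sum_jT_j^0(f,g_\lambda).\tag{5}$$
Let $K$ be a large power of two, and split
$$f=S_{\mu/K}f+\Pi_\mu f+\sum_{n\ge1}\Delta_{2^nK\mu}f,\qquad\Pi_\mu=S_{K\mu}-S_{\mu/K}.$$

*Step 1: nonstationary terms.* The multiplier of $V_{j,m}$ has phase $\xi P_j+\eta Q_j$. For $m\le0$, its amplitude contains the factor $1-e^{-i\eta(Q_j-Q_j^0)}$. This factor is $O(2^m)$ together with all the derivatives required in Lemma 2.

Apply that lemma with $Y=\lambda$ and $R=X\ell_j$, taking $X=\mu$ and $X=2^nK\mu$ respectively. It gives
$$|V_{j,m}(S_{\mu/K}f,g_\lambda)|\lesssim2^{-|m|}\mathcal Mf\,\mathcal Mg_\lambda,\tag{6}$$
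$$|V_{j,m}(\Delta_{2^nK\mu}f,g_\lambda)|\lesssim2^{-(|m|+n)/2}\,\mathcal M(\Delta_{2^nK\mu}f)\,\mathcal Mg_\lambda.\tag{7}$$
In (7) we used $\min(1,2^m)(1+2^{n+m})^{-1}\le2^{-(|m|+n)/2}$.

The function estimated in (6) has spectrum in $\lambda/4\le|\xi|\le4\lambda$, so we sum in $j$ using (2). We sum (7) in $j$ by Cauchy–Schwarz. The Fefferman–Stein and Littlewood–Paley inequalities then give bounds that are summable in $m$ and $n$.

*Step 2: stationary terms.* For $m\le0$, the mean value theorem and the frequency support of $g_\lambda$ give
$$|V_{j,m}(\Pi_\mu f,g_\lambda)|\lesssim2^m\,T_j^+(|\Pi_\mu f|,\mathcal Mg_\lambda).$$
By Lemma 1, the sum over $j$ has norm $O(2^m)$.

For $m>0$, we claim that there is $\delta_0=\delta_0(p,q)>0$ with
$$\Big\|\sum_j|T_j(\Pi_\mu f,g_\lambda)|\Big\|_r\lesssim2^{-\delta_0m}\|f\|_p\|g\|_q.\tag{8}$$
Lemma 1 gives (8) without decay for all $p,q$.

On each component of $D$, substitute $s=P_j(u)/\ell_j$ and rescale $x$ by $\ell_j$. Lemma 4 then applies with parameters $\beta_j,\theta_j$ and frequency $\lambda\ell_j$, whose product is $2^m$. So each operator $(f,g)\mapsto T_j(f,\Delta_\lambda g)$ has norm $O(2^{-m/28})$ at $p=q=4$.

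By Lemma 1 the same operator has norm $O(1)$ at $p=q=4/3$. Hence it has norm $O(2^{-m/56})$ at $p=q=2$. Cauchy–Schwarz in $j$ proves (8) for $p=q=2$. Linearizing the absolute values and interpolating again proves (8) in general.

This bounds the first term in (5).

*Step 3: the model terms.* For $\lambda\in2^{\mathbb Z}$, the set $J(\lambda)=\{j\in J:\lambda e_j>1\}$ is an interval. The last sum in (5) equals $\sum_\lambda T^0_{J(\lambda)}(f,g_\lambda)$.

In the flat case, Step 1 applies to $(P,Q^0)$ and bounds the nonstationary part of this sum. What remains is
$$\sum_\lambda T^0_{J(\lambda)}(\Pi_{\beta\lambda}f,g_\lambda).$$
This expression and $T_J^0(f,g)$ are both bounded by $C[\mathcal T^0]\|f\|_p\|g\|_q$.

In the curved case, $T_j^0(f,g)=g\cdot(\mathcal K_j*f)$. The kernel $\mathcal K_j$ has mean zero, is supported in $|s|\lesssim\ell_j$, and satisfies $|\mathcal K_j|+\ell_j|\mathcal K_j'|\lesssim\ell_j^{-1}$. Put $\mathcal K_{J'}=\sum_{j\in J'}\mathcal K_j$. By (H3) and Calderón–Zygmund theory, the maximal truncation $\mathcal K^*f=\sup_{J'}|\mathcal K_{J'}*f|$ is bounded on $L^p$. This handles $T_J^0$.

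For the last sum in (5), write $f=S_{\lambda/8}f+\sum_{n\ge-2}\Delta_{2^n\lambda}f$. The first part is handled by (2) and the bound
$$|\mathcal K_{J(\lambda)}*S_{\lambda/8}f|\lesssim\mathcal M(\mathcal K^*f).$$
For the other parts, one integration by parts gives
$$|\mathcal K_{J(\lambda)}*\Delta_{2^n\lambda}f|\lesssim\sum_{j\in J(\lambda)}(2^n\lambda\ell_j)^{-1}\mathcal M(\Delta_{2^n\lambda}f)\lesssim2^{-n}\mathcal M(\Delta_{2^n\lambda}f),$$
because $\ell_j\gtrsim e_j$. We sum in $\lambda$ by Cauchy–Schwarz, and then in $n$.

*Step 4: the maximal operator.* It suffices to consider nonnegative Schwartz functions. Write $g=S_{1/e_j}g+\sum_{m>0}g_\lambda$. The estimates (6)–(8) did not use the sign of the kernel, so they hold for $T_j^+$. They control the supremum over $j$ of the terms with $m>0$.

For the remaining term, $|Q_j-Q_j^0|\lesssim e_j$ implies
$$|S_{1/e_j}g(x+Q_j(u))|\lesssim\mathcal Mg(x+Q_j^0(u)).$$
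It therefore contributes at most $CM_J^0(f,\mathcal Mg)$. In the curved case this is $\lesssim\mathcal Mf\,\mathcal Mg$. ∎

## 6. Constructing the model on an annulus

Call a holomorphic function $F$ *$\epsilon$-monomial* on an annulus if
$$\big|F(z)/(a_Fz^{n_F})-1\big|\le\epsilon$$
there, for some real $a_F\ne0$ and some integer $n_F$.

**Proposition 6.** For each $C_0$ there is $\epsilon>0$ with the following property. Let $0\le\tau_0<\tau_1\le\infty$. Let $P,Q$ be holomorphic in $|z|<\tau_1$, real on the real axis, and zero at $0$. Suppose that $P$, $Q$, $P-Q$ and, unless it vanishes identically, $\kappa$ are $\epsilon$-monomial on $\tau_0<|z|<\tau_1$, with exponents at most $C_0$ in modulus.

Let $J$ be a finite interval such that, for $j\in J$,
$$2^{10}\tau_0<2^j<2^{-10}\tau_1,\qquad|Q(2^j)|\le C_0|P(2^j)|,\qquad|P(2^j)|\le C_0|(P-Q)(2^j)|.\tag{9}$$

1. If $n_P\ne n_Q$, then $\|T_J\|+\|M_J\|\lesssim1$.
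2. If $n_P=n_Q=n$, there is a real $\alpha\ne0,1$, independent of $J$, such that
$$\|T_J\|\lesssim1+\|H_{t,\alpha t}\|,\qquad\|M_J\|\lesssim1+\|M_{t,\alpha t}\|.$$
If $n=1$, then $\alpha=Q'(0)/P'(0)$.

The implicit constants depend only on $C_0,p,q$.

*Proof.* Assume $J\neq\emptyset$. Each use of Cauchy's estimates shrinks the annulus by a factor of $2$ at both ends, and (9) leaves room for this.

By the argument principle, the exponents of $P$, $Q$ and $P-Q$ are at least $1$. For each of these functions,
$$F'=n_Fa_Fz^{n_F-1}(1+O(\epsilon)).$$
Thus (H1) holds with geometric sequences $\ell_j\sim|a_P|2^{jn_P}$ and $\beta_j\ell_j\sim|a_Q|2^{jn_Q}$. By Lemma 1, we may discard any bounded number of scales.

*Case 1.* The sequence $\beta_j$ is geometric, nonconstant and bounded. After discarding $O(1)$ scales we have $\beta_j\le\epsilon$. For $|z|\sim2^j$, the quotient $Q'/(P'-Q')$ is then a constant times $z^{n_Q-n_P}(1+O(\epsilon))$. Cauchy's estimates give
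$$\kappa P^2=\frac{n_P-n_Q}{n_P}+O(\epsilon).$$
So (H2) and (H3) hold with $\theta_j=1$, and the curved case of Proposition 5 applies.

*Case 2: choice of the model.* Put $\alpha_0=a_Q/a_P$. By (9), $|\alpha_0|\lesssim1$ and $|1-\alpha_0|\gtrsim1$. On the annulus we can write
$$\frac{Q'}{P'-Q'}=\frac{\alpha_0}{1-\alpha_0}\,e^{L},\qquad|L|+|zL'|\lesssim\epsilon,$$
with $L$ holomorphic.

Let $\langle F\rangle$ denote the constant Laurent coefficient of $F$. It is the mean of $F$ on every circle $|z|=\tau$ in the annulus, so
$$\max_{|z|=\tau}|F-\langle F\rangle|\le\pi\max_{|z|=\tau}|zF'|.\tag{10}$$
Define
$$b=\langle L\rangle,\qquad c=\langle L'/P'\rangle,\qquad\alpha=\sigma_{\alpha_0}(b),\qquad W=L-b-cP.$$
The numbers $b,c,\alpha$ are real. Also, $b$, $cP$ and $W$ are $O(\epsilon)$ on the annulus. By the maximum principle, $cP=O(\epsilon)$ on the whole disc bounded by its outer circle. Therefore
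$$Q^0=\Gamma_{\alpha,c}(P),\qquad E=Q-Q^0$$
are holomorphic on that disc and vanish at $0$.

By (4), $Q'=P'\sigma_\alpha(cP+W)$ and $(Q^0)'=P'\sigma_\alpha(cP)$. Hence $(P,Q^0)$ satisfies (H1), and
$$|E'|\sim|\alpha P'W|.\tag{11}$$

If $n=1$, then $P'/a_P$ and $Q'/a_Q$ are $1+O(\epsilon)$ on the whole disc. So $L$ extends to the disc, $b=L(0)$, and $\alpha=Q'(0)/P'(0)$.

*The size of $E$.* We have $(W'/P')'=\kappa P'$ and
$$\langle W'/P'\rangle=\langle W\rangle=\langle E\rangle=0.$$
Three applications of (10), together with (11), give
$$|W'/P'|\lesssim|\kappa P|,\qquad|W|\lesssim|\kappa P^2|,\qquad|E|\lesssim|\alpha\kappa P^3|.$$
If $\kappa\equiv0$, then $Q=Q^0$ and no comparison is needed.

Otherwise, Cauchy's estimates give
$$|\kappa P^2|(\tau)\lesssim\max_{\tau/2\le|z|\le2\tau}|W|\lesssim1.$$
Combining the first inequality with (11) and Cauchy's estimate for $E'$ yields $|\alpha\kappa P^3|(\tau)\lesssim\max_{|z|=4\tau}|E|$. Consequently
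$$\max_{|z|=\tau}|E|\sim|\alpha a_\kappa a_P^3|\,\tau^k,\qquad k=n_\kappa+3n.$$
By Schwarz's lemma, $\tau^{-1}\max_{|z|=\tau}|E|$ is nondecreasing. So either $\#J=O(1)$, and we are done, or $k\ge1$.

If $k\ge1$, choose a geometric sequence of powers of two $\theta_j\sim|\kappa P^2|(2^j)$. Then $e_j$ is a constant multiple of $2^{kj}$, so (H3) holds. Cauchy's estimates give (H2) and $\|Q_j-Q_j^0\|_{C^3}\lesssim e_j$. The flat case of Proposition 5 applies.

*Bounding the model.* It remains to bound $\|M_J^0\|$ and $[\mathcal T^0]$. The first bound follows from the substitution $s=P(t)$ and Lemma 3.

For the second, note that $zP'/P-n$ is bounded on the annulus and has mean zero. Estimating its Laurent coefficients gives
$$|tP'(t)/P(t)-n|\lesssim\tau_0/|t|+|t|/\tau_1.$$
Thus, for $J'=[j_0,j_1]$, the operator $T^0_{J'}$ differs by an error term from
$$\frac1n\int_{2^{j_0}<|t|<2^{j_1}}f(x+P(t))\,g\big(x+\Gamma_{\alpha,c}(P(t))\big)\,\frac{P'(t)}{P(t)}\,dt.$$
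Substitute $s=P(t)$ on each half-line. Replacing the limits $P(\pm2^{j_i})$ by $a_P(\pm2^{j_i})^n$ produces another error term.

If $n$ is even, the two resulting integrals cancel. If $n$ is odd, they add up to $\pm n^{-1}B^c_{v_0,v_1}$, where $v_i=|a_P|2^{nj_i}$. Lemma 3 gives $[\mathcal T^0]\lesssim1+\|H_{t,\alpha t}\|$. ∎

## 7. A single scale at the critical exponent

**Lemma 7.** Let $P,Q$ be polynomials of degree at most $d$ with coefficients $O(1)$, and put $R=P-Q$. Let $Z$ consist of $0$ and the real parts of the zeros of $R'$. Suppose that, for an integer $\nu\ge1$,
$$|R'(t)|\gtrsim\operatorname{dist}(t,Z)^\nu\qquad(t\in D).$$
Then $\|T_0^+\|\lesssim1$ whenever $r\ge\nu/(\nu+1)$.

*Proof.* For $r\ge1$, use the inequalities of Minkowski and Hölder. Assume $r<1$ and $f,g\ge0$. For $z\in Z$ and $l\ge0$, put
$$U_l=\{t\in D:\operatorname{dist}(t,Z)=|t-z|\in(2^{-l},2^{1-l}]\}.$$
These sets cover $D$ up to a null set. Fix $z$; only $|z|\le4$ matters. Translating $f$ and $g$, assume $P(z)=Q(z)=0$. Put
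$$A_l(x)=\int_{U_l}f(x+P(t))\,g(x+Q(t))\,dt,\qquad F=(\mathcal Mf\,\mathcal Mg)^r.$$
It suffices to prove $\sum_l\int A_l^r\lesssim\int F$.

Suppose $U_l\neq\emptyset$, and let $w=\inf_{U_l}|R'|$. Then $2^{-l\nu}\lesssim w\lesssim1$. If $t\in U_l$ and $|t'-z|\le2^{1-l}$, then $|t'-\zeta|\le5|t-\zeta|$ for every zero $\zeta$ of $R'$. So $|R'(t')|\lesssim w$. It follows that on $U_l$,
$$|R|\lesssim h:=2^{-l}w,\qquad|P|,|Q|\lesssim2^{-l}.$$

Let $I$ range over dyadic intervals of length $2^{-l}$, and $I'$ over those of length $\delta_l=2^{-l(\nu+1)}\lesssim h$. The map $(x,t)\mapsto(x+P,x+Q)$ is at most $d$-to-one, with Jacobian at least $w$. Hence
$$\int_IA_l\lesssim\frac1{wh}\int_{CI}\Big(\int_{y-Ch}^{y+Ch}f\Big)\Big(\int_{y-Ch}^{y+Ch}g\Big)dy\lesssim2^{-l}\delta_l\sum_{I'\subset C'I}\inf_{I'}F^{1/r}.$$
By Hölder's inequality on each $I$,
$$\int A_l^r\lesssim2^{-l}\delta_l^r\sum_I\Big(\sum_{I'\subset I}\inf_{I'}F^{1/r}\Big)^r.$$
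The assumption on $r$ says that $2^{-l}\delta_l^r\le\delta_l$. Minkowski's inequality in $\ell^{1/r}$ therefore gives
$$\int A_l^r\lesssim\int_0^\infty\delta_l\sum_I\big(\#\{I'\subset I\cap\{F>s\}\}\big)^r\,ds.$$

The set $\{F>s\}$ is open, and each interval $I'$ inside it lies in a single component $O$. For each component,
$$\sum_l\delta_l\sum_I\big(\#\{I'\subset I\cap O\}\big)^r\lesssim\sum_{l:\,\delta_l\le|O|\le2^{-l}}\delta_l^{1-r}|O|^r+\sum_{l:\,2^{-l}<|O|}|O|\,2^{-l\nu(1-r)}\lesssim|O|.$$
Since $x\mapsto x^r$ is subadditive, we may sum over the components. Integration in $s$ completes the proof. ∎

## 8. Proofs of the theorems

For Schwartz functions, $T_J\to H_{P,Q}$ pointwise as $J\uparrow\mathbb Z$. Also $M_{P,Q}\lesssim\sup_JM_J$. For the upper bounds it therefore suffices to estimate $T_J$ and $M_J$ uniformly in $J$.

### Decomposition of the scales

Consider $P$, $Q$, $P-Q$, and the curvatures of the six pairs $(P_i-P_k,P_l-P_k)$, where $(P_1,P_2,P_3)=(P,Q,0)$ and $\{i,l,k\}=\{1,2,3\}$. Omit any of these functions that vanish identically. The others are rational functions with $O_d(1)$ nonzero zeros and poles $\zeta$ in total.

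Factorization shows that they are all $\epsilon$-monomial, with exponents $O_d(1)$, on each annulus avoiding the sets
$$|\zeta|/C\le|z|\le C|\zeta|,\qquad C=C(d,\epsilon).$$
So $\mathbb Z$ splits into $O_{d,\epsilon}(1)$ *exceptional scales* and $O_d(1)$ intervals, called *gaps*. Each gap satisfies the first condition in (9) for one such annulus. After a further bounded subdivision, the moduli of the monomials approximating $P$, $Q$ and $P-Q$ have a fixed order on each gap.

### Proof of Theorem A

The exceptional scales are bounded by the inequalities of Minkowski and Hölder.

On a gap, consider the form $\int T_J(f,g)h$. Its inputs are evaluated at $x$, $x+P$ and $x+Q$. Translating $x$ by $-P(t)$ or $-Q(t)$ permutes their roles, and all three exponents $p,q,r'$ lie in $(1,\infty)$.

The longest and the shortest of the three differences have a common endpoint. We may therefore relabel so that
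$$|Q|\lesssim|P-Q|\lesssim|P|$$
on the gap, with absolute constants. Since $|P|\le|Q|+|P-Q|$, condition (9) holds.

Proposition 6 bounds $T_J$ by $C(1+\sup_{\alpha\ne0,1}\|H_{t,\alpha t}\|)$, at the permuted exponents. This supremum is finite. Indeed, the same symmetry lets us place $x$ at the middle one of the three points, which reduces it to (1).

If one of $P$, $Q$, $P-Q$ vanishes identically, symmetry lets us assume $Q=0$. If also $P=0$, the operator vanishes. Otherwise, on each gap, $T_J(f,g)=g\cdot(\mathcal K_J*f)$ is bounded as in Step 3 of Proposition 5. ∎

### Proof of Theorem B

*Necessity.* By dilation, the curves $\gamma(\tau t)/\tau$ give operators of the same norm for all $\tau>0$. Let $\tau\to0$ and apply Fatou's lemma with $f,g\in C_c^\infty$. This gives
$$\|H_{at}\|\le\|H_\gamma\|,\qquad\|M_{at}\|\le\|M_\gamma\|.$$
For $a=-1$, the limiting operators are the Hilbert transform and the maximal function of $fg$, up to constants. If $0\le fg\not\equiv0$, they decay only like $1/|x|$, so they are not in $L^r$.

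Now let $a\ne-1$. We use the example of [Li, LX]. Put $R(t)=t+\gamma(t)$, and let $t_0$ be a real zero of $R'$ of multiplicity $\nu\geq1$. Then $t_0\ne0$.

Take nonnegative bump functions $f,g$ of height $1$ and width comparable to $s$, centred at $0$ and $R(t_0)$ respectively. For small $s$, both operators have size $\gtrsim s$ on an interval about $t_0$ of length comparable to $s^{1/(\nu+1)}$. Boundedness forces
$$s^{1+\frac1{r(\nu+1)}}\lesssim s^{1/r},$$
that is, $r\ge\nu/(\nu+1)$.

*Sufficiency on the gaps.* The case $\gamma\equiv0$ is trivial. Otherwise let $(P,Q)=(-t,\gamma)$, with $|1+a|\ge\delta$. Cauchy's inequality gives $\max_{|z|=\tau}|P-Q|\ge\delta\tau$. Therefore
$$\max_{|z|=\tau}(|P|+|Q|)\lesssim_\delta\max_{|z|=\tau}|P-Q|\qquad(\tau>0).\tag{12}$$
So (9) holds on each gap, after interchanging $(f,P,p)$ with $(g,Q,q)$ if necessary.

If $n_P=n_Q$ on a gap, the common exponent is $1$. Then $\alpha=-a$, or $\alpha=-1/a$ with the inputs interchanged. In either case the model line operator has the same norm as $H_{at}$, respectively $M_{at}$. By Proposition 6, the gaps contribute at most $C(d,p,q,\delta)(1+\|H_{at}\|)$, and likewise for $M$.

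*Sufficiency on the exceptional scales.* Rescale $t$ by $2^j$, and rescale $x$ by $\max_{|z|=2^j}|P-Q|$. By (12), the new $P$ and $Q$ have coefficients $O(1)$, and the largest coefficient of $(P-Q)'$ has modulus $\gtrsim1$.

For part 1, Lemma 7 applies with exponent $\max(\nu,1)$ and with constants depending on $\gamma$. The case $\nu=0$ is covered because $r>1/2$.

For part 2, write $(P-Q)'=b\prod(t-\zeta)$. Then $|b|\prod(1+|\zeta|)\gtrsim1$. Moreover,
$$|t-\zeta|\gtrsim(1+|\zeta|)\operatorname{dist}(t,Z)\qquad(t\in D).$$
Hence $|(P-Q)'(t)|\gtrsim\operatorname{dist}(t,Z)^{d-1}$ with a uniform constant, and Lemma 7 applies with exponent $d-1$. ∎

### Proof of Theorem C

By hypothesis, (9) holds for all sufficiently small scales and for all sufficiently large scales, after interchanging the inputs if necessary. Proposition 6, together with [LT] and [La], bounds these two ranges for $r>2/3$. Lemma 7, with exponent $\max(\nu,1)$, bounds each of the finitely many remaining scales. ∎

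### Non-polynomial curves

Proposition 6, with $\tau_0=0$, applies to real-analytic germs. It shows that the operators along any pair of nonzero real-analytic germs vanishing at $0$, truncated to small $|t|$, are bounded for $r>2/3$, provided $Q/P\not\to1$.

Proposition 5 needs only $C^4$ regularity. Suppose a curve in the class of [L2] has limiting profiles $c_\pm|t|^s$, $s\ne0,1$, at zero and at infinity. Then the curved case applies near both ends, after interchanging the inputs if necessary. This recovers the theorem of [L2] for such curves when $q<\infty$. We make no claim for other profiles.
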